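\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\ga}{\gamma}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Planar lattices have bounded page number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hasse diagram of any planar lattice can be embedded in a
book with 28 pages, with the elements placed on the spine in the order of a
linear extension. This answers a question raised by Nowakowski and Parker in
1989. The best published bound was $O((n\log n)^{2/3})$ for a lattice with
$n$ elements. The proof regards the diagram as a plane bipolar orientation,
and builds the linear extension from directed paths of the dual orientation.
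When the diagram is bipartite, two pages suffice. The results apply in
particular to the crossing-free Hasse diagrams of permutations.
\end{abstract}

\maketitle

\section{Introduction}

In 1989, Nowakowski and Parker carried the notion of a book embedding over
from graphs to ordered sets~\cite{NP}. One lists the elements of a poset
along a line, in the order of a linear extension, and distributes the edges
of its Hasse diagram among \emph{pages}, so that no two edges of the same
page have alternating endpoints. The least possible number of pages is the
\emph{page number} of the poset. Without the constraint on the order, four
pages suffice for any planar graph~\cite{Yan}. Nowakowski and Parker asked
whether a constant number of pages suffices for planar posets, and whether it
does for \emph{planar lattices}. Alzohairi later conjectured that the answer
is negative for posets and positive for lattices~\cite{Alz}.

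We settle here the question on lattices: \emph{every planar lattice has page
number at most $28$}.

Constant bounds were known for several families of planar diagrams. Two pages
suffice for series-parallel ones~\cite{AR}, for $N$-free ones~\cite{MS}, and
for some families defined by the shapes of their faces~\cite{BDDDMP}. Acyclic
outerplanar digraphs~\cite{JMU2} and upward planar 3-trees~\cite{FFR} also
have bounded page number. On the other hand, there are planar posets that
require four pages~\cite{Hung} and even five~\cite{Merker}, and the page
number is unbounded for lattices drawn upward on a sphere rather than in the
plane~\cite{ARK}. For arbitrary planar lattices with $n$ elements, the best
published bound that we know of is $O((n\log n)^{2/3})$. It is due to
Jungeblut, Merker and Ueckerdt~\cite{JMU1}, who prove it for all upward
planar graphs and list the case of lattices as open.

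A related setting appears in the work of Bonichon, Bousquet-M\'elou and Fusy on
Baxter permutations~\cite{BBF}. They turn a crossing-free Hasse diagram of
points in the plane into a plane bipolar orientation. The two coordinate
orders of the points are then read off two spanning trees, and the symmetries
of the square become duality and mirror symmetry. We also work with plane bipolar
orientations, but the two coordinate orders are not good enough for our purpose: in
the product of two chains of size $m$, each of them has $m$ pairwise crossing
edges. We therefore build another linear extension. Its initial segments are
directed paths of the dual orientation, which we trace mostly along two fixed
trees, one pointing left and the other pointing right.

Two ideas come from earlier work. Laying out consecutive layers in
opposite directions, so that the edges between them are nested, is a
classical device~\cite{HR,Yan}. The recursion that keeps every region bounded
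by three pieces, thanks to Sperner's lemma, follows Pilipczuk and
Siebertz~\cite{PS} and Dujmovi\'c \emph{et al.}~\cite{DJMMUW}. The new
ingredient is a local rule (Lemma~\ref{lem:face}) that allows all the
nesting requirements to coexist. This is where we use the fact that a Hasse
diagram has no transitive edge.

\medskip
The paper is organized as follows. Section~\ref{sec:prelim} gathers
definitions and standard facts. In Section~\ref{sec:main} we state the
results and outline the construction. Section~\ref{sec:cuts} introduces
\emph{cuts} and \emph{links}, and shows how a partially built linear
extension can be refined. The main theorem is proved in
Section~\ref{sec:proof}. Section~\ref{sec:spe} deals with bipartite diagrams
and with permutations, and we close with a few questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Posets and book embeddings}
All posets and graphs are finite. The edges of a Hasse diagram are oriented
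from the smaller element (the \emph{tail}) to the larger one (the
\emph{head}). A poset is \emph{planar} if its diagram can be drawn without
crossings, with all edges going upward. A planar poset is a lattice if and
only if it has a least and a greatest element~\cite{BFR,KR}.

Let $\prec$ be a linear extension of an acyclic digraph, that is, a total
order on its vertices in which each tail precedes the corresponding head. An
edge $uv$ \emph{passes over} a vertex $w$ if $u\prec w\prec v$. Two edges
$uv$ and $u'v'$ \emph{cross} if $u\prec u'\prec v\prec v'$ or
$u'\prec u\prec v'\prec v$. In this case, each passes over an endpoint of the
other. A \emph{page} is a set of pairwise non-crossing edges. The \emph{page
number} is the least $k$ such that, for some linear extension, the edges can
be partitioned into $k$ pages.

Two kinds of pages will be used. A \emph{star} is a set of edges with a
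common endpoint. A set of edges is \emph{nested} if the intervals $[u,v]$
that they span are totally ordered by inclusion.

\subsection{Plane bipolar orientations}\label{sec:bip}
A \emph{plane bipolar orientation} is an acyclic orientation of a planar map
with a single source and a single sink, called the \emph{poles}, both
incident to the outer face. We draw it with its edges going upward, and split
the outer face into a \emph{left} and a \emph{right outer face}. The
following facts are classical~\cite{FOR,TT}; see also
\cite[Section~2.2]{BBF}.
\begin{itemize}
\item[--] Around a non-polar vertex $v$, the incoming edges are consecutive,
and so are the outgoing edges. The two faces that separate these groups are
the \emph{left face} and the \emph{right face} of~$v$.
\item[--] An inner face $f$ is bounded by two internally disjoint directed
paths, its \emph{left} and \emph{right sides}, going from the \emph{source}
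of $f$ to its \emph{sink}. The internal vertices of the left side are the
\emph{left vertices} of $f$; their right face is $f$. \emph{Right vertices}
are defined in the same way.
\item[--] Orient each dual edge from the face on its left to the face on its
right. The resulting \emph{dual} $O^*$ is a plane bipolar orientation, whose
poles are the two outer faces of $O$. The inner faces of $O^*$ correspond to
the non-polar vertices of $O$. The face that contains $v$ is bounded by two
directed paths from the left face of $v$ to its right face. One crosses the
incoming edges of $v$, the other its outgoing edges.
\end{itemize}
We identify each edge with its dual. The word \emph{vertex} always refers to
$O$, while the faces of $O$, seen as vertices of $O^*$, are also called
\emph{nodes}. For an inner face $f$, we denote by $\ell_1,\dots,\ell_p$ the
edges of its left side and by $r_1,\dots,r_q$ those of its right side, from
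bottom to top. In $O^*$, the \emph{left edges} $\ell_i$ enter $f$ and the
\emph{right edges} $r_j$ leave it.

An edge is \emph{transitive} if another directed path joins its tail to its
head. The diagram of a planar lattice with at least two elements is a plane
bipolar orientation without transitive edges. In such an orientation,
\begin{equation}\label{eq:two}
p\ge 2 \quad\hbox{and}\quad q\ge 2 \qquad\hbox{for every inner face.}
\end{equation}

\section{Main results}\label{sec:main}

\subsection{Planar lattices}

\begin{Theorem}\label{thm:main}
Every plane bipolar orientation without transitive edges has page number at
most $28$. In particular, every planar lattice has page number at most $28$.
\end{Theorem}

The theorem is proved in Section~\ref{sec:proof}. Here is an outline.

A linear extension is a maximal chain of down-sets, and we construct this
chain gradually. The edges that leave a down-set form a directed path of the
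dual orientation, which we call a cut. Each new cut contains some edges that
belong to no earlier cut, and we want these to fit on a few pages. To this
end we commit all later cuts to rules of two forms: ``a cut that contains the
edge $\ell$ also contains the next edge $r$'', and ``a cut that contains $r$
also contains the previous edge $\ell$''. A sequence of edges tied together
by rules of the same form is nested in the final order. We shall see that, as
long as each face carries at most one rule of each form, a new cut can be
drawn through any prescribed edge at the cost of two nested sets.

The cuts divide the plane into regions, which are intervals of the final
order. We subdivide the regions in rounds. A round uses seven pages, and is
designed so that every region is bounded by edges from at most three rounds.
Four sets of seven pages then suffice.

\subsection{Specializations}
The bound drops to two when the diagram has no odd cycle.

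\begin{Theorem}\label{thm:bip}
Every planar lattice whose Hasse diagram is bipartite has page number at
most~$2$.
\end{Theorem}

Two pages are already needed for the Boolean lattice with four elements.
Theorem~\ref{thm:bip} covers all graded planar lattices, for which one can
simply lay out the ranks in alternating directions~\cite{HR}. It also covers
the bicolored diagrams $\phi(\pi)$ that are associated with Baxter
permutations in~\cite{BBF}; these are $N$-free, and so fall under~\cite{MS}
as well. It may be seen as an upward counterpart of the two-page embeddings
of bipartite planar graphs~\cite{FOP}.

We next state two consequences of Theorem~\ref{thm:main}. The \emph{Hasse
diagram of a permutation} $\pi$ is that of the points $(i,\pi(i))$ under the
product order, drawn with straight edges. It is crossing-free if and only if
$\pi$ avoids the barred pattern $21\bar354$, that is, if every occurrence of
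$2143$ extends to an occurrence of $21354$~\cite{BMB}.

\begin{Corollary}\label{cor:perm}
The Hasse diagram of a permutation avoiding $21\bar354$ has page number at
most $28$.
\end{Corollary}

\begin{Corollary}\label{cor:trans}
Let $O$ be a plane bipolar orientation without multiple edges, and let $X$ be
a set of vertices containing an endpoint of each transitive edge. Then $O$
has page number at most $28+|X|$.
\end{Corollary}

These three statements are proved in Section~\ref{sec:spe}.

\section{Cuts and links}\label{sec:cuts}

Fix a plane bipolar orientation without transitive edges, with vertex set
$V$, source $s$ and sink $t$. Add two vertices $\hat s$ and $\hat t$, with
edges $\hat s s$ and $t\hat t$, and call the result $O$. All vertices of $V$
are now non-polar, and~\eqref{eq:two} still holds.

\subsection{Chains of cuts}
A \emph{cut} is a directed path $\ga$ of $O^*$ from the left outer face to
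the right outer face. It separates the vertices of $O$ into those lying below
it, which form a set $D(\ga)$ containing $\hat s$, and those lying above it.
The edges between the two parts are exactly the edges of $\ga$, and they all
have their tail in $D(\ga)$. Thus $D(\ga)$ is a down-set. We write
$\ga\le\ga'$ if $D(\ga)\subseteq D(\ga')$.

A cut $\ga$ visits an inner face $f$ if and only if $D(\ga)$ contains the
source of $f$ but not its sink. It then enters $f$ by the only left edge that
leaves $D(\ga)$, and exits by the only right edge that leaves $D(\ga)$.
Hence, if $\ga\le\ga'$ both visit $f$, the entry of $\ga$ is weakly below
that of $\ga'$, and the same holds for their exits.

Let $\cC$ be a chain of cuts that includes the two one-edge cuts $\hat ss$
and $t\hat t$. An edge is \emph{used} if it belongs to a cut of $\cC$. For
two consecutive cuts $\ga^-<\ga^+$ of $\cC$, we write $D^\pm=D(\ga^\pm)$, and
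call $R=D^+\setminus D^-$ a \emph{block}. The blocks partition $V$, and an
edge is unused if and only if its endpoints lie in the same block. An edge is
\emph{inner} to $R$ if both its endpoints are in $R$. It is \emph{available}
for $R$ if it is inner to $R$ or belongs to $\ga^-$ or $\ga^+$. Every edge
with an endpoint in $R$ is available.

\begin{Lemma}\label{lem:between}
A cut $\ga$ made of edges available for $R$ satisfies
$\ga^-\le\ga\le\ga^+$.
\end{Lemma}
\begin{proof}
An available edge has its head outside $D^-$ and its tail in $D^+$. A vertex
of $D^-$ is reached from $\hat s$ by a directed path inside $D^-$. This path
contains no edge of $\ga$, so the vertex lies in $D(\ga)$. In the same way, a
vertex outside $D^+$ is joined to $\hat t$ by a path containing no edge of
$\ga$, and so lies outside $D(\ga)$.
\end{proof}

\subsection{Links}
Let $f$ be an inner face. We say that $(\ell_i,r_j)$ is
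\begin{itemize}
\item[--] a \emph{forward pair} if ($j=1$ and $i<p$) or ($j=q$ and $i>1$),
\item[--] a \emph{backward pair} if ($i=1$ and $j<q$) or ($i=p$ and $j>1$).
\end{itemize}
The \emph{default successor} of $\ell_i$ is $r_1$ if $i<p$, and $r_q$ if
$i=p$. The \emph{default predecessor} of $r_j$ is $\ell_1$ if $j<q$, and
$\ell_p$ if $j=q$. By~\eqref{eq:two}, a left edge and its default successor
form a forward pair, and a right edge and its default predecessor form a
backward pair. These two maps define the two trees mentioned in the
introduction.

A \emph{forward link} at $f$ is a forward pair $(\ell,r)$, regarded as the
rule that a cut containing $\ell$ must contain $r$. A \emph{backward link} at
$f$ is a backward pair $(\ell,r)$, regarded as the rule that a cut containing
$r$ must contain $\ell$.

\begin{Definition}
A chain of cuts $\cC$ and a set of links $\cL$ form an \emph{admissible
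system} if
\begin{itemize}
\item[(A1)] every cut of $\cC$ obeys every link of $\cL$, and both edges of
every link are used;
\item[(A2)] each face carries at most one forward link and at most one
backward link, and if it carries both, they have no edge in common.
\end{itemize}
\end{Definition}

A pair $(\ell,r)$ formed of a left edge and a right edge of $f$ is
\emph{legal} if any forward link starting with $\ell$ ends with $r$, and any
backward link ending with $r$ starts with $\ell$. A cut obeys all links if
and only if all its pairs of consecutive edges are legal. Observe that
\begin{equation}\label{eq:straight}
(\ell_1,r_1)\ \hbox{ and }\ (\ell_p,r_q)\ \hbox{ are always legal.}
\end{equation}
Indeed, $(\ell_1,r_1)$ is the only forward pair starting with $\ell_1$ and
the only backward pair ending with $r_1$, and similarly for $(\ell_p,r_q)$.

These definitions have two symmetries. Taking the mirror image of $O$
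exchanges the forward and backward notions. Turning $O$ upside down, that is,
reflecting it in a horizontal line and reversing its edges, preserves forward
and backward pairs and exchanges $\ga^-$ and $\ga^+$.

\subsection{Crossing a face}
The next lemma says that a new cut, on entering a face, can either join an
existing cut or be extended by a new forward link.

\begin{Lemma}\label{lem:face}
Consider an admissible system, a block $R$ lying between $\ga^-$ and $\ga^+$,
and an inner face $f$ having a left vertex in $R$. One of the following
holds.
\begin{itemize}
\item[(a)] One of the cuts $\ga^-,\ga^+$ exits $f$ by an edge $r$ such that
$(\ell,r)$ is legal for every available left edge $\ell$ of $f$.
\item[(b)] The face $f$ carries no forward link, and has a right edge inner
to $R$. Moreover, for every left edge $\ell$ inner to $R$, there is a right
edge $r$ inner to $R$ such that $(\ell,r)$ is a forward pair.
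\end{itemize}
If $f$ lies on no cut of $\cC$, then {\rm(b)} holds, and one can take for $r$
the default successor of~$\ell$.
\end{Lemma}

\begin{proof}
Let $w\in R$ be a left vertex of $f$. If $\ga^\pm$ visits $f$, we denote its
entry by $a^\pm$ and its exit by $b^\pm$. On the left side of $f$, the edge
$a^-$ lies below $w$ and the edge $a^+$ lies above $w$. In particular
$a^-\ne\ell_p$ and $a^-\ne a^+$. The only used edges among the available left
edges are $a^-$ and $a^+$. Call a right edge \emph{free} if no backward link
ends with it.

\smallskip\noindent{\bf Case 1.} \emph{One of $\ga^-,\ga^+$ visits $f$ and
has a free exit.}
If a forward link starts with $a^-$ or $a^+$, let $r$ be its second edge. By
(A1), it is the exit of the corresponding cut, and by (A2) it is free and
there is no other forward link at $f$. Otherwise, let $r$ be any free edge
among $b^-,b^+$. In both cases (a) holds.

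\smallskip\noindent{\bf Case 2.} \emph{One of $\ga^-,\ga^+$ visits $f$, and
neither has a free exit.}
The two cuts cannot both visit $f$, for they would both exit by the second
edge of the backward link, and hence both enter by its first edge. Up to
turning $O$ upside down, we may assume that only $\ga^-$ visits $f$. Then
$(a^-,b^-)$ is a backward link. As $a^-\neq\ell_p$, we have $a^-=\ell_1$ and
$b^-\neq r_q$.

The source of $f$ lies in $D^+$, and $\ga^+$ does not visit $f$. So the sink
of $f$ lies in $D^+$, and thus in $R$. All cuts of $\cC$ that visit $f$ are
therefore weakly below $\ga^-$. They enter by $\ell_1$ and exit weakly below
$b^-$. Hence $r_q$ is unused, and is inner to $R$. Moreover, $\ell_1$ is the
only used left edge. Since it belongs to the backward link, (A1) and (A2)
show that $f$ carries no forward link. Finally, $(\ell_i,r_q)$ is a forward
pair for all $i>1$. Thus (b) holds.

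\smallskip\noindent{\bf Case 3.} \emph{Neither $\ga^-$ nor $\ga^+$ visits
$f$.}
The source of $f$ is not in $D^-$, for otherwise its sink, and hence $w$,
would be in $D^-$. Similarly, its sink is in $D^+$. So all edges of $f$ are
inner to $R$, there is no link at $f$, and (b) holds with the default
successor.
\end{proof}

\subsection{Adding cuts}
Let $e$ be an edge inner to a block $R$. The \emph{forward run} from $e$ is
the sequence of inner edges $e_0=e,e_1,\dots,e_k$ built as follows. Suppose
that $e_i$ has been defined and enters the node $f$.
\begin{itemize}
\item[--] If $f$ is the right outer face, stop.
\item[--] Otherwise, by~\eqref{eq:two}, an endpoint of $e_i$ is a left vertex
of $f$, so that Lemma~\ref{lem:face} applies. If (a) holds, stop. We call
\emph{continuation} of the run the final portion of $\ga^-$ or $\ga^+$ that
starts with the edge $r$ given by (a).
\item[--] If (a) does not hold, let $e_{i+1}$ be the edge given by (b) for
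$\ell=e_i$, and record the forward link $(e_i,e_{i+1})$. If $f$ lies on no
cut of $\cC$, we always choose the default successor.
\end{itemize}
As $O^*$ is acyclic, the run stops, and it does so at a node of $\ga^-$ or
$\ga^+$. Followed by its continuation (if any), it forms a directed path of
available edges that ends at the right outer face. The \emph{backward run}
from $e$ is the mirror notion. It goes leftward, records backward links, and
follows default predecessors at the nodes that lie on no cut.

We use runs in two operations. In both, all choices refer to the system as it
stands before the operation.

\medskip\noindent{\bf Cutting an inner edge $e$ of $R$.}
Add to $\cC$ the cut formed by the backward and forward runs from $e$ and
their continuations. Add to $\cL$ the links recorded by the two runs.

\medskip\noindent{\bf Isolating a vertex $v$ of $R$.}
Let $f$ be the right face of $v$. We first define a directed path $\beta$
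from $f$ to the right outer face. It is empty if $f$ is that face. Otherwise,
apply Lemma~\ref{lem:face} to $f$. If (a) holds, $\beta$ is the final portion
of $\ga^-$ or $\ga^+$ starting with $r$. If not, choose a right edge $r$ of
$f$ inner to $R$, and let $\beta$ be the forward run from $r$ followed by its
continuation. No link is recorded at $f$ itself.

Define symmetrically a path $\alpha$ from the left outer face to the left
face of $v$. Add to $\cC$ the two cuts
$$
\alpha\cdot(\hbox{incoming edges of }v)\cdot\beta
\qquad\hbox{and}\qquad
\alpha\cdot(\hbox{outgoing edges of }v)\cdot\beta ,
$$
and add to $\cL$ the links recorded by the runs. The down-sets of these two
cuts differ only by $v$, so $\{v\}$ is now a block.

\begin{Proposition}\label{prop:ops}
Both operations transform an admissible system into an admissible system.
\end{Proposition}

\begin{proof}
The new cuts consist of available edges. By Lemma~\ref{lem:between}, $\cC$
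remains a chain.

Let us check that the new cuts obey the old links, by examining their pairs
of consecutive edges.
\begin{itemize}
\item[--] Two consecutive edges of a run were unused, and so belong to no old
link.
\item[--] Two consecutive edges of $\ga^-$, or of $\ga^+$, form a legal pair
by (A1).
\item[--] Where a new cut joins $\ga^-$ or $\ga^+$, or branches off it, as
prescribed by Lemma~\ref{lem:face}(a) or its mirror version, the pair is
legal by that lemma. This includes the pairs at the left and right faces of
$v$, since the edges incident to $v$ are available.
\item[--] If the right face of $v$ is an inner face where (a) fails, it
carries no forward link, and the first edge of $\beta$ was unused. So the
pair there is legal. The left face of $v$ is treated symmetrically.
\item[--] Two consecutive outgoing edges of $v$ are the edges $\ell_1$ and
$r_1$ of a face, and two consecutive incoming edges are the edges $\ell_p$
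and $r_q$ of a face. These pairs are legal by~\eqref{eq:straight}.
\end{itemize}
The two edges of a new link belong to every new cut and to no old cut. So all
cuts obey the new links, and (A1) holds.

A new forward link is placed at a face that had none. Its edges were unused,
so it shares no edge with an old backward link. The mirror statement holds
for new backward links. Finally, all new links lie along a single directed
path of the acyclic graph $O^*$, hence at distinct faces. This proves (A2).
\end{proof}

\subsection{Regions}
Let $R$ be the block between $\ga^-$ and $\ga^+$. Since $O^*$ is acyclic, the
common nodes of these cuts occur in the same order on both. Between two
successive common nodes, the cuts either follow the same edge or enclose a
disc. Each disc contains at least one vertex, and $R$ is the set of vertices
lying in the discs.

We say that $R$ is a \emph{region} if there is only one disc. The cycle $Z$
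of $O^*$ that bounds this disc is then the \emph{boundary} of $R$. Since no
cut of $\cC$ lies strictly between $\ga^-$ and $\ga^+$, the open disc is a
face of the subgraph of $O^*$ formed by the used edges. The edges of $Z$ are
the used edges having an endpoint in $R$. The edges strictly inside $Z$ are
those inner to~$R$.

\begin{Lemma}\label{lem:split}
In an admissible system, any block can be split into regions by adding cuts,
without adding links and without using new edges. The system remains
admissible.
\end{Lemma}

\begin{proof}
Suppose that $\ga^-$ and $\ga^+$ enclose at least two discs. Let $f$ be the
node at which the leftmost disc ends; it is an inner face. Let $a^\pm$ and
$b^\pm$ be the entries and exits of $\ga^\pm$ at $f$. We may follow $\ga^+$
up to $f$ and then $\ga^-$, or the other way round. By
Lemma~\ref{lem:between}, both cuts lie between $\ga^-$ and $\ga^+$, and both
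separate the leftmost disc from the others. By induction, it suffices to show
that one of the pairs $(a^+,b^-)$ and $(a^-,b^+)$ is legal.

By (A1), if $(a^+,b^-)$ is not legal, then
\begin{itemize}
\item[(i)] $(a^+,b^+)$ is a forward link and $b^+\neq b^-$, or
\item[(ii)] $(a^-,b^-)$ is a backward link and $a^+\ne a^-$.
\end{itemize}
If $(a^-,b^+)$ is not legal, then
\begin{itemize}
\item[(iii)] $(a^-,b^-)$ is a forward link and $b^+\neq b^-$, or
\item[(iv)] $(a^+,b^+)$ is a backward link and $a^+\ne a^-$.
\end{itemize}
Now (i) and (iii) give two forward links at $f$, while (ii) and (iv) give two
backward links. The other two combinations give a forward link and a backward
link with the same edges. Each of the four contradicts (A2).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We start from the admissible system with the two cuts $\hat ss$ and $t\hat t$
and no link. Its only block, $V$, is a region. We then proceed in
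\emph{rounds}, each of which subdivides a region with at least two vertices.
An edge \emph{belongs} to the round in which it is first used. The two added
edges $\hat ss$ and $t\hat t$ belong to a dummy round $0$. Between rounds, we
maintain the following property, which holds initially.
\begin{itemize}
\item[$(\star)$] \emph{Every block is a region. The boundary of every region
with at least two vertices can be divided into at most three arcs, each
consisting of edges that belong to a single round.}
\end{itemize}

\subsection{One round}
Let $R$ be a region with at least two vertices. Let $Z$ be its boundary, and
$\Delta$ the closed disc bounded by $Z$.

Assume first that $Z$ has at least three edges. Subdividing arcs if
necessary, we write $Z$ as the concatenation of exactly three arcs
$Z_1,Z_2,Z_3$ as in $(\star)$, each with at least one edge. Give the color
$i$ to all nodes of $Z_i$ except the last one.

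For a node $g$ strictly inside $Z$, start from its lowest left edge and
follow default predecessors until a node of $Z$ is first reached. This
defines a directed path $P(g)$ from $Z$ to $g$. Give $g$ the color of the
first node of $P(g)$. For a node $g$ of $Z$, let $P(g)$ be reduced to $g$.

\begin{Lemma}\label{lem:sperner}
Some vertex $v\in R$ is incident to faces $g_1,g_2,g_3$ of respective colors
$1,2,3$.
\end{Lemma}
\begin{proof}
This is Sperner's argument. Call an edge of $O^*$ in $\Delta$ \emph{special}
if its two nodes have colors $1$ and $2$. Exactly one edge of $Z$ is special,
and each edge strictly inside $Z$ borders two faces of $O^*$ in $\Delta$. So
one of these faces is bordered by an odd number of special edges. A cycle
that misses one of the three colors has an even number of special edges.
Hence this face sees all three colors, and we take for $v$ the vertex that it
contains.
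\end{proof}

During the round, $T$ denotes the subgraph of $O^*$ formed by the edges
incident to $v$, which make up a cycle around $v$, and by all the edges first
used in this round. It is contained in $\Delta$. The round has three steps.

\medskip\noindent{\bf Step 1.} Isolate $v$. The graph $T$ then consists of
the cycle around $v$ and of at most two runs attached to it, so it is
connected. It contains $g_1$, $g_2$ and $g_3$. It also contains a node of
$Z$, namely the node where the forward run stops, or the right face of $v$ if
there is no forward run.

\medskip\noindent{\bf Step 2.} For $i=1,2,3$ in turn, if $T$ contains no node
of $Z$ of color $i$, do the following. The path $P(g_i)$ starts at a node $z$
of $Z$ of color $i$, which is not in $T$, and ends at $g_i\in T$. Let $e$ be
its first edge that ends at a node of $T$. This edge lies neither on $Z$ nor
in $T$, so it is unused. Cut the edge $e$.

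The nodes of $P(g_i)$ strictly between $z$ and the end of $e$ lie neither on
$Z$ nor in $T$, and hence on no cut. So the backward run from $e$ follows
default predecessors, and retraces $P(g_i)$ at least as far as $z$. After
this operation, $T$ contains $z$ and is still connected.

Since $T$ already met $Z$ after Step~1, at most two edges are cut in Step~2.

\medskip\noindent{\bf Step 3.} Split all blocks contained in $R$ into
regions, using Lemma~\ref{lem:split}.

\medskip
If $Z$ has only two edges, we choose $v\in R$ arbitrarily and omit Step~2.

By Proposition~\ref{prop:ops} and Lemma~\ref{lem:split}, the system remains
admissible throughout the round. The edges that belong to the round have both
endpoints in $R$, and are covered by
\begin{equation}\label{eq:seven}
\hbox{one star (at $v$), at most three forward runs and at most three
backward runs.}
\end{equation}

\begin{Lemma}\label{lem:star}
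Property $(\star)$ holds at the end of the round.
\end{Lemma}

\begin{proof}
Only the regions contained in $R$ have to be examined. Let $R'\neq\{v\}$ be
one of them. Its open disc $\Delta'$ is a face of $Z\cup T$. Let $Z'$ be its
boundary. An edge that lies both on $Z$ and in $T$ is incident to $v$, and so
is not on $Z'$. The edges of $Z'$ that are not on $Z$ belong to the current
round.

The nodes of $T$ divide $Z$ into paths, which we call \emph{gaps}. No used
edge other than those of $Z$ meets an internal node of a gap from within
$\Delta$. Thus $Z'$ contains a whole gap as soon as it contains one of its
edges.

We claim that $Z'$ contains at most one gap. Otherwise, draw a simple curve
through $\Delta'$ joining the middles of two edges of $Z'$ that lie in
different gaps. This curve is disjoint from $T$, and divides $\Delta$ into
two parts, each containing a node of $T$. This is impossible, as $T$ is
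connected.

Hence $Z'$ consists of at most one gap and of one arc belonging to the
current round. It remains to see that a gap can be divided into at most two
arcs, each belonging to a single round. This is clear if $Z$ has two edges.
Otherwise, call \emph{corners} the three nodes at which the arcs $Z_i$ meet.
If two corners were internal nodes of the same gap, then all nodes of some
arc $Z_i$ would be internal to this gap, and $T$ would contain no node of $Z$
of color $i$. This is excluded by Step~2.
\end{proof}

\subsection{The pages}
Each round turns a new vertex into a singleton block. So after finitely many
rounds all blocks are singletons, and all edges are used. The chain $\cC$
then defines a linear extension $\prec$ of $V$. A set that was a block at
some stage is an interval of $\prec$.

An edge $uw$ belongs to exactly those cuts of $\cC$ whose down-set contains
$u$ and not $w$. By (A1), if $(\ell,r)$ is a forward link, the interval
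spanned by $\ell$ is therefore contained in the interval spanned by $r$. For
a backward link, the inclusion is reversed. Consequently every run is nested.
By~\eqref{eq:seven}, the edges that belong to a given round can be
partitioned into at most seven pages, which we number from $1$ to $7$.

Now give each round other than round $0$ a label in $\{1,2,3,4\}$, in
chronological order. By $(\star)$, when a round subdivides a region $R$, the
edges of the boundary of $R$ belong to at most three earlier rounds. Choose a
label that differs from theirs.

We claim that two edges $e$ and $e'$ that belong to distinct rounds with the
same label do not cross. Assume that $e$ belongs to the later round, and let
$R$ be the region that this round subdivides. Both endpoints of $e$ lie in
the interval $R$. If $e$ and $e'$ crossed, then $e$ would pass over an
endpoint of $e'$, which would thus lie in $R$. As $e'$ was already used when
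this round began, it would be on the boundary of $R$. This contradicts the
choice of the label.

Therefore, the edges with a given label and a given number form a page. This
gives at most $4\times7=28$ pages, and proves Theorem~\ref{thm:main}. \qed

\section{Specializations}\label{sec:spe}

\subsection{Bipartite diagrams}
For a bipartite diagram, growing and shrinking edges can be made to alternate
everywhere, and the recursion is not needed.

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Color the vertices properly in black and white, and give each edge the color
of its tail. Colors alternate along directed paths. The two sides of a face
start with edges of the same color, and end with edges of the same color.

List the inner faces $f_1,\dots,f_m$ according to a linear extension of the
dual orientation. Let $O_k$ be the union of the left border of the diagram
and of the boundaries of $f_1,\dots,f_k$, and let $B_k$ be the right border
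of $O_k$. The path $B_k$ is obtained from $B_{k-1}$ by replacing the left
side of $f_k$ by its right side. We construct by induction a linear extension
of $O_k$ in which no two edges of the same color cross, and such that
\begin{itemize}
\item[(1)] the endpoints of each black edge of $B_k$ are consecutive,
\item[(2)] no white edge of $O_k$ passes over a vertex of $B_k$.
\end{itemize}
For $k=0$, we order the vertices along the left border.

Let $k\ge1$, and let $x_1,\dots,x_{q-1}$ be the right vertices of $f_k$, from
bottom to top. By~\eqref{eq:two}, the left side of $f_k$ contains a black
edge. Let $h$ be the lowest one. Insert $x_1,\dots,x_{q-1}$, in this order,
between the endpoints of $h$, with one exception: if $r_q$ is black, then so
is $\ell_p$, and we insert $x_{q-1}$ just before the sink of $f_k$, between
the endpoints of $\ell_p$. This gives a linear extension of $O_k$.

Let us check (1). If $r_1$ is black, then $h=\ell_1$, and $x_1$ is not the
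exceptional vertex since $r_2$ is white. So $x_1$ comes just after the source
of $f_k$. If $r_q$ is black, its endpoints are consecutive by construction.
Any other black edge of the right side joins two vertices inserted
consecutively in $h$. The remaining black edges of $B_k$ are not affected. In
particular, the new black edges pass over no vertex, and so cross no edge.

Each new vertex has been inserted between the two consecutive endpoints of a
black edge of $B_{k-1}$. A white edge of $O_{k-1}$ passing over the new
vertex would also pass over one of these endpoints, which is excluded by (2).
The new white edges join consecutive vertices of the chain $B_k$, and so pass
over no vertex of $B_k$. This proves (2). Since the new white edges have
their endpoints on $B_k$, they cross no white edge.

For $k=m$, the two colors are the two pages.
\end{proof}

\subsection{Permutations and general orientations}

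\begin{proof}[Proof of Corollary~\ref{cor:perm}]
Let $\pi$ have size $n$, and add the points $(0,0)$ and $(n+1,n+1)$. Neither
of them takes part in an occurrence of $2143$, so the enlarged permutation
still avoids $21\bar354$. Its Hasse diagram is crossing-free, and has a least
and a greatest element. It is thus the diagram of a planar lattice. It
contains the diagram of $\pi$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trans}]
Deleting the transitive edges of $O$ does not change its reachability
relation. It leaves a plane bipolar orientation with the same linear
extensions, to which Theorem~\ref{thm:main} applies. The deleted edges are
covered by $|X|$ stars, each of which is a page.
\end{proof}

\section{Final comments}
The constant $28$ is very unlikely to be optimal. We have charged each round
for seven pages, although a region need not be adjacent to all seven. It
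would be interesting to determine the largest page number of a planar
lattice. By Theorem~\ref{thm:bip}, an example that needs more than two pages
must have a face of odd degree.

The proof does not address the question of Nowakowski and Parker for general
planar posets. Completing a planar diagram into a bipolar orientation may
make some of its edges transitive, and then~\eqref{eq:two} fails. The
obstacle is easy to locate. If a face has a single left edge and several
right edges, the cuts through the left edge cannot all take the same exit, so
no forward link can be placed there. A natural intermediate case is that of
planar posets having a least element, but possibly several maximal ones. Is
their page number bounded?

\end{document}
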